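\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathsf P}
\newcommand{\cT}{\mathcal T}
\newcommand{\sn}{\operatorname{sn}}
\title{An exact first-passage time constant\\ for the planar random-cluster model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compute the asymptotic time constant of an undirected first-passage percolation model on $\Z^2$. In the free critical random-cluster measure with $q>4$, open edges are crossed at no cost and closed edges carry independent standard exponential passage times. We prove that the time constant in the direction $(1,1)$ is asymptotic to $4\pi e^{-\pi^2/\sqrt{q-4}}$ as $q\downarrow4$. This is $\pi/4$ times the decay rate of the two-point function in the same direction. We also obtain an explicit lower bound for every $q>4$. The proof introduces a growth process, with rates depending on the winding of its front, that is solvable for every $q>4$. Its speed is computed by the Bethe ansatz, and the winding is shown to be negligible as $q\downarrow4$.
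\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

By Menger's theorem, the largest number of disjoint open crossings of a planar region is the size of a minimal cut. It is therefore a first-passage time on the dual lattice. For critical percolation this number is tight, and its behavior in long annuli is described by the monochromatic arm exponents of~\cite{BN}. The two-arm exponent was computed in~\cite{NQSZ}. Recently, Cai~\cite{Cai} characterized the three-arm exponent, and outlined the extension to more arms, by removing a cluster that touches the boundary and deriving a closed equation in the remaining domain.

When the correlation length is finite, the minimal cut grows linearly. Its rate is the time constant of first-passage percolation, whose evaluation is one of the oldest problems in the subject; see~\cite{ADH}. Explicit values are known for certain directed models, beginning with~\cite{Rost}, and on random triangulations~\cite{CLG}.

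However, these methods do not apply on a Euclidean planar lattice when geodesics may turn and backtrack at every scale. In that setting we know of no previous exact evaluation of a positive time constant, even in a limiting regime. The closest result is that of Yao~\cite{Yao21}: the rescaled limit shape of near-critical Bernoulli first-passage percolation on the triangular lattice converges to a disk. Its radius is not explicit.

In this paper we evaluate such a constant for the random-cluster model near the point $q=4$ where its phase transition changes order. We keep from~\cite{Cai} the idea of removing boundary-touching clusters, and carry it out directly on the lattice. The key is a choice of boundary length for which the removal is exactly solvable.

\subsection{The time constant and its explicit value}

Let $q>4$, and let $\phi^0$ be the free random-cluster measure on $\Z^2$ at $p=\sqrt q/(1+\sqrt q)$; see~\cite{Gri}. Put
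\[
 n=\sqrt q=2\cosh\lambda,\qquad \lambda>0,\qquad r=e^{-\lambda}.
\]
By~\cite{DGHMT}, the probability that the cluster of the origin reaches graph distance $m$ is $e^{-m/\xi+o(m)}$, where
\begin{equation}\label{xi}
 \xi^{-1}=\lambda+2\sum_{m\ge1}\frac{(-1)^m}{m}\tanh(m\lambda)\sim 8e^{-\pi^2/\sqrt{q-4}}\qquad(q\downarrow4).
\end{equation}
Let $(t_e)$ be independent exponential variables of mean one, independent of the configuration. An edge $e$ costs $0$ if it is open and $t_e$ if it is closed. Write $T(x,y)$ for the infimum of the costs of paths from $x$ to $y$. The subadditive ergodic theorem gives the almost sure limit
\[
 \mu_q=\lim_{m\to\infty}\frac{T(0,(m,m))}{m}.
\]
The dual configuration has the wired law. If its open edges are given the capacities $t_e$, then $\mu_q$ is its maximal flow across a diagonal line, per step $(1,1)$ along that line.

\begin{theorem}\label{main}
For every $q>4$,
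\begin{equation}\label{mustar}
 \mu_q\ \ge\ \mu_q^*:=\frac{1-e^{-2\lambda}}2\sum_{m\in\Z}\frac{(-1)^m}{\cosh(m\lambda)}.
\end{equation}
Moreover, $\mu_q/\mu_q^*\to1$ as $q\downarrow4$. In particular,
\[
 \mu_q\sim4\pi\,e^{-\pi^2/\sqrt{q-4}}\qquad\text{and}\qquad \frac{\mu_q}{2/\xi}\longrightarrow\frac\pi4 .
\]
\end{theorem}

Here $2/\xi$ is the decay rate of $\phi^0(0\leftrightarrow(m,m))$. The passage times in Theorem~\ref{main} are symmetric, and all paths are allowed.

\subsection{Proof strategy}

We work on a cylinder. A first-passage ball grows by choosing each boundary edge at rate one and absorbing the cluster behind it. In Section~\ref{s:growth} we replace the rate one by $\nu=\cosh(\lambda w)/\cosh(\lambda/2)$, where $w$ is the winding of the front. The modified process has three exact properties. It meets the next cluster surrounding the cylinder at a constant rate $s$, whatever the shape of the front. The upper boundary of such a cluster gives an excessive measure for it. Finally, the law of its ancestral line is controlled by that of a contact between two such clusters. Together these properties bound the true passage time from both sides.

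The cancellation behind them is that of the parafermionic observable~\cite{Smi}, in the real form used for $q>4$ in~\cite{BDS}; see also the boundary identities in~\cite{DC}. Their role is similar to that of Burke's property in directed models~\cite{BCS}. The growth rule was suggested by the uniform exploration of $\mathrm{CLE}_4$~\cite{WW}.

Section~\ref{s:bethe} reads $s$, and the density of loops surrounding the cylinder, from one transfer matrix eigenvalue. Section~\ref{s:long} deduces estimates on long loops by reflection positivity.

The remaining difficulty is that the relevant distances span about $1/\lambda$ scales. A bound of order one on the winding per scale would therefore give only $\nu=O(1)$. In Section~\ref{s:winding} we prove a law of large numbers for the winding, which gives $\nu\to1$. This uses the crossing estimates of~\cite{DT} and the arm exposition theorem of~\cite{GMM}. Section~\ref{s:proof} passes from the cylinder to the plane.

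\subsection{Other directions and fluctuations}

Theorem~\ref{main} is an equality only as $q\downarrow4$, and it concerns only the diagonals. The correlation length becomes isotropic in this limit~\cite{MM}, and we expect the ratio $\pi/4$ to hold in every direction. A heuristic extension of our argument predicts that, for $0\le u\le2$, the decay rate of $\E[e^{-uT(0,x)}]$ is asymptotically $\sin(\pi u/4)$ times that of $\phi^0(0\leftrightarrow x)$. This would give the lower tail expected in the KPZ class. We do not prove either prediction.

\paragraph{Conventions.}
We fix $q_0>4$ and take $4<q\le q_0$. Positive constants $c,C$ may depend on $q_0$. Throughout, $N\ge\xi^4$ is a sufficiently large power of two, so that $1/\lambda\le C\log N$. The notation $o(1)$ refers to $N\to\infty$, uniformly over such $q$. We put $k=e^{-1/\xi}$. The domain Markov property, the FKG inequality and comparison of boundary conditions are used freely.

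\section{The cylinder and a solvable growth process}\label{s:growth}

Rotate and rescale the lattice so that the primal vertices are the points $(i,j)\in\Z^2$ with $i+j$ even, and the dual vertices are those with $i+j$ odd. The vertex $(m,m)$ becomes $(0,2m)$. Each unit square, or \emph{tile}, contains one primal edge, with which we identify it. Draw in each tile the two quarter circles that avoid its open diagonal, primal or dual. These \emph{arcs} form loops, and on a finite planar graph a configuration has weight $n^{\#\text{loops}}$~\cite{BKW}. A \emph{strand} is a segment of a loop.

Let $\phi_N$ be the random-cluster measure on the infinite cylinder $i\in\Z/2N\Z$. By finite energy it is unique and ergodic, and all its loops are finite. It is invariant under duality composed with the shift $(1,0)$. A loop or cluster is \emph{essential} if it surrounds the cylinder, and \emph{contractible} otherwise. Clusters are primal unless stated otherwise. A loop is essential exactly when the primal and dual clusters along it both are. Define:
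\begin{itemize}
\item $\varrho$, the mean number of essential loops per unit height;
\item $s$, equal to $2N$ times the probability that a given boundary vertex of the free half-cylinder $\{j\ge0\}$ lies in an essential cluster;
\item $\mu^{(N)}=\lim_h T((0,0),(0,h))/h$, the time constant of the cylinder;
\item $\cT$, the event that the edge $e_0$ in $[0,1]^2$ joins two distinct essential clusters.
\end{itemize}
On $\cT$, let $\nu\ge1$ be the weight~\eqref{nu} of either arc in $e_0$. The aim of this section is the following comparison.

\begin{proposition}\label{compare}
We have $\phi_N[\nu;\cT]=\varrho s/(4N)$ and
\[
 \frac{\varrho}{2s}\le\mu^{(N)}\le\frac{\varrho}{2s}\bigl(1+C\sqrt\delta\,\bigr),
 \qquad\text{where}\quad \delta=\frac{\phi_N[\nu(\nu-1)^2;\cT]}{\phi_N[\nu;\cT]}.
\]
\end{proposition}

\subsection{Winding and the local cancellation}

Orient a simple essential $C^1$ curve towards increasing $i$, and lift it to a periodic curve $\tilde\gamma$ in the plane. On $\{t<t'\}$, the argument of $\tilde\gamma(t')-\tilde\gamma(t)$ has a unique continuous branch that tends to zero as $t'\to\infty$. Write its limit as $t'\downarrow t$ in the form $\pi w/2$, and call $w$ the \emph{winding} at time $t$. It varies continuously under isotopies. Hence:
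\begin{itemize}
\item attaching a contractible loop to an essential one by flipping a tile does not change $w$ on the rest of the essential loop;
\item two noncrossing essential curves that run side by side through a tile have the same winding there.
\end{itemize}
The branch vanishes when $t'-t$ is one period. During a period a loop crosses a horizontal line $O(N)$ times, so $|w|\le CN$.

For an arc of an essential loop, evaluate $w\in\Z+\frac12$ at its midpoint and set
\begin{equation}\label{nu}
 \nu=\frac{\cosh(\lambda w)}{\cosh(\lambda/2)}\ge1.
\end{equation}
Let $\epsilon=1$ for a left turn and $\epsilon=-1$ for a right turn. The increment of $\sinh(\lambda w)$ along the arc is a constant multiple of $\epsilon\nu$. Every essential loop therefore satisfies
\begin{equation}\label{sum}
 \sum_{\text{arcs}}\epsilon\,\nu=0.
\end{equation}

\begin{lemma}\label{flip}
If the two arcs of a tile lie on different essential loops, their terms $\epsilon\nu$ cancel. If one lies on an essential loop and the other on a contractible loop, then flipping the tile gives an essential loop that visits it twice. Every double visit arises in this way, and the contributions of the two configurations to the expectation of $\sum\epsilon\nu$ at this tile cancel.
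\end{lemma}

\begin{proof}
In the first case the arcs have equal windings and opposite turns. In the second, let the essential arc have turn $\epsilon$ and winding $w$. The flip divides the probability by $n$ and creates two arcs with turn $-\epsilon$ and windings $w\pm1$. Now use
\[
 \cosh(\lambda(w-1))+\cosh(\lambda(w+1))=n\cosh(\lambda w).
\]
Conversely, flipping a double visit splits an essential loop into an essential loop and a contractible one.
\end{proof}

\subsection{Removing a boundary-touching cluster}

A \emph{wall} $\Gamma$ is a simple essential dual circuit, identified with the set of primal edges that it crosses. Define $\nu_\Gamma(e)$ by~\eqref{nu}, using the winding of $\Gamma$ at $e$. Let $\phi_\Gamma$ be the free measure on the graph above $\Gamma$. Write $C_e$ for the cluster of the upper endpoint of $e\in\Gamma$, and put
\[
 g(\Gamma,e)=\nu_\Gamma(e)\,\phi_\Gamma(C_e\text{ is essential}).
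\]

\begin{lemma}\label{constant}
For every wall, $\sum_{e\in\Gamma}g(\Gamma,e)=s$.
\end{lemma}

\begin{proof}
Truncate the cylinder by a flat free boundary at height $h$. Sum~\eqref{sum} over all essential loops and take expectations. Interior tiles cancel by Lemma~\ref{flip}. The arcs along $\Gamma$ turn left and those along the top turn right, so their expected total weights agree. Along the top, $\nu=1$. Let $h\to\infty$. The two ends decouple, since a closed row of tiles appears between them with probability tending to one. The contribution of the top tends to $s$.
\end{proof}

Fix a wall $\Gamma$ and a nonempty set $S$ of endpoints of its edges, all on one side. Let $E$ be the event that the edges of $\Gamma$ are closed and every vertex of $S$ lies in an essential cluster. On $E$ this is a single cluster. Let $\gamma$ be the loop between it and the dual cluster of $\Gamma$.

Call a closed edge $f\notin\Gamma$ an \emph{entrance} if it joins an essential cluster to a contractible cluster meeting $S$, and opening it produces $E$. Such a tile contains one essential arc, whose weight we denote by $\nu(f)$.

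\begin{lemma}\label{entrance}
We have
\[
 \phi_N\Bigl[\sum_{f\text{ entrance}}\nu(f)\Bigr]\le
 \phi_N\Bigl[\sum_{f\in\Gamma\text{ visited by }\gamma}\nu_\Gamma(f)\,;\,E\Bigr].
\]
\end{lemma}

\begin{proof}
The loop $\gamma$ turns one way in closed tiles and the other way in open tiles. By~\eqref{sum}, the two total weights are equal. Take expectations on $E$. The tiles of $\Gamma$ are closed and give the right side of the inequality.

Consider a tile outside $\Gamma$. If $\gamma$ meets another essential loop there, the tile is open. Indeed, the next essential loop across the dual cluster lies on the other side of $\Gamma$. Single visits next to a contractible loop cancel, by Lemma~\ref{flip}, with the double visits whose flip preserves $E$.

For each remaining double visit, the flip moves a vertex of $S$ into a contractible cluster. So the tile is open, and closing it gives an entrance. This correspondence is bijective, and by Lemma~\ref{flip} these terms sum to the left side. Thus the right side equals the left side plus the nonnegative contribution of open tiles shared with another essential loop.
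\end{proof}

We now define a Markov chain on walls. At rate $\nu_\Gamma(e)$, select $e\in\Gamma$ and sample $C_e$ from $\phi_\Gamma$. If $C_e$ is essential, kill the chain. Otherwise remove $C_e$ and move to the wall bounding the remaining infinite component. The new edges of the wall are the \emph{children} of $e$. Edges that stay in the wall keep their weights. By Lemma~\ref{constant}, the killing time $\zeta$ is exponential with rate $s$.

Let $\pi(\Gamma)$ be the $\phi_N$-probability that $\Gamma$ is closed and all its lower endpoints lie in an essential cluster. Every essential cluster has exactly one such \emph{upper wall}.

\begin{lemma}\label{burke}
Let $(P_t)$ be the semigroup of the killed chain. Then $\pi P_t\le\pi$. Moreover, starting from $\Gamma$, the probability that the chain is killed by time $u$ through $e\in\Gamma$ or one of its descendants is at most $u\,g(\Gamma,e)$.
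\end{lemma}

\begin{proof}
Take for $S$ all lower endpoints of $\Gamma$. Under $\pi$, a transition into $\Gamma$ comes from an essential cluster, an edge $f$ of its upper wall, and a contractible cluster behind $f$. This edge is an entrance. By Lemma~\ref{entrance}, the flow into $\Gamma$ is at most $\pi(\Gamma)\sum_{f\in\Gamma}\nu_\Gamma(f)$, which is the flow out. Hence $\pi P_t\le\pi$.

For the second claim, let $D_t\subset\Gamma_t$ consist of $e$, if it is still present, and its descendants in the wall. Put $G_t=\sum_{f\in D_t}g(\Gamma_t,f)$, and $G_t=0$ after killing. An edge leading to an essential cluster cannot be swallowed. By the domain Markov property, an edge $f\in D_t$ therefore contributes to the drift of $G_t$ the quantity $\nu_{\Gamma_t}(f)$ times
\[
 \phi_{\Gamma_t}\Bigl[\sum_{f'}\nu(f');\,C_f\text{ contractible}\Bigr]
 -\phi_{\Gamma_t}\Bigl[\sum_{f''}\nu_{\Gamma_t}(f'');\,C_f\text{ essential}\Bigr].
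\]
Here $f'$ runs over edges from $C_f$ to an essential cluster, and $f''$ over edges of $\Gamma_t$ leading to an essential cluster. This difference is nonpositive by Lemma~\ref{entrance}, with $S$ the upper endpoint of $f$. Thus $\E G_t\le g(\Gamma,e)$. Since $G_t$ is the rate of killing through $D_t$, integration gives the claim.
\end{proof}

\subsection{Passage between consecutive essential clusters}

\begin{proof}[Proof of Proposition~\ref{compare}]
Modulo vertical translations, $\pi$ has mass $\varrho/2$ per unit height. Let $\bar\pi$ be the normalized law. All $2N$ edges of a row are equivalent under symmetries of the cylinder, so for $F\ge0$,
\begin{equation}\label{palm}
 2N\phi_N[\nu F(\nu);\cT]=\frac\varrho2\sum_\Gamma\bar\pi(\Gamma)\sum_{e\in\Gamma}g(\Gamma,e)F(\nu_\Gamma(e)).
\end{equation}
Taking $F=1$ proves the first assertion.

Let $T'$ be the passage time from a typical essential cluster to the next. A long path must meet each intervening essential cluster, and moves within it for free. The ergodic theorem therefore gives $\mu^{(N)}=(\varrho/2)\E T'$.

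Start the chain from the upper wall of the first cluster, which has law $\bar\pi$. Realize it with the actual configuration, selecting an edge $e$ at time $t_e/\nu(e)$ after it enters the wall if it is still there. Since $\nu\ge1$, induction along a path shows that each of its vertices falls below the wall no later than its accumulated cost, unless the chain has been killed. Hence $T'\ge\zeta$ and $\E T'\ge1/s$.

Conversely, let $e(t)\in\Gamma_t$ be the ancestor of the killing edge. The ancestral line gives a path between the two clusters, so
\[
 T'\le\int_0^\zeta\nu(e(t))\,dt.
\]
Both parts of Lemma~\ref{burke}, together with~\eqref{palm}, give
\[
 \E\Bigl[\int_0^\zeta(\nu(e(t))-1)^2dt\,;\,\zeta\le u\Bigr]\le u^2s\delta.
\]
Apply Cauchy--Schwarz on each event $m-1<s\zeta\le m$ and sum. This yields
\[
 \E T'\le\frac1s+\sum_{m\ge1}\Bigl(\frac{m^2\delta}{s}\Bigr)^{1/2}\Bigl(\frac{me^{1-m}}{s}\Bigr)^{1/2}\le\frac{1+C\sqrt\delta}{s}.\qedhere
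\]
\end{proof}

\section{The Bethe ansatz and the two rates}\label{s:bethe}

Both $\varrho$ and $s$ are exponentially small in $N$. We need their ratio.

\begin{proposition}\label{rates}
We have $2\varrho/s=(1+o(1))\mu_q^*$, and both $\varrho$ and $s$ lie between $N^{-C}k^N$ and $N^Ck^N$.
\end{proposition}

\subsection{The transfer matrix and the boundary contact}

Let $V(z)$ be the transfer matrix of a row of tiles. It acts on homotopy classes of noncrossing pairings of $2N$ points on the top of a half-cylinder. The two states of a tile have weights
\[
 a=z^{1/2}-rz^{-1/2},\qquad b=z^{-1/2}-rz^{1/2}.
\]
Contractible loops have weight $n$, and essential loops have weight $\tilde n=2\cos\theta>0$. The matrices $V(z)$ commute by the Yang--Baxter equation. The matrix $V(1)$ is nonnegative and primitive. Let $\Lambda(z)$ be the eigenvalue of $V(z)$ on its Perron vector. Then
\begin{equation}\label{rho}
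 \varrho=\tilde n\,\partial_{\tilde n}\log\Lambda(1)\big|_{\tilde n=n}.
\end{equation}
Close the top by $N$ small arcs, and let $P$ be the probability that a given one lies on an essential loop. At $\tilde n=n$ we have $s=2NP$.

\begin{lemma}\label{expand}
As $z\to0$,
\[
 (z/r)^N\Lambda(z)=\tilde n+z\Bigl[-2N\tilde n\,\frac{n^2-2}{n}+NP\,\frac{(n^2-4)(\tilde n^2-n^2)}{n\tilde n}\Bigr]+O(z^2).
\]
\end{lemma}

\begin{proof}
Consider two adjacent tiles capped by a small arc. One of their four states, of weight $ab$, joins the two bottom ends and lets the horizontal strand pass. The other three join each bottom end to the nearer side. Their total weight is $a^2+b^2+nab=r(n^2-4)$.

Expand the capped row in powers of $ab$. The leading term reproduces the $N$ small arcs and adds an essential loop. In the next term one small arc is sent around the cylinder, which changes its loop from essential to contractible or conversely. Pairing with the Perron vector gives
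\[
 \Lambda=\tilde n(ab)^N+Nr(n^2-4)(ab)^{N-1}\Bigl[P\frac n{\tilde n}+(1-P)\frac{\tilde n}n\Bigr]+O(|ab|^{N-2}).
\]
Substitute $ab=-(r/z)(1-nz+z^2)$ and recall that $N$ is even.
\end{proof}

\subsection{Construction of the Bethe roots}

Orienting loops as in~\cite{BKW} gives a linear map from pairings to arrow configurations. It intertwines $V(z)$ with the six-vertex transfer matrix with twist $e^{\pm i\theta}$, weights $a,b$, and anisotropy $-\cosh\lambda$. For distinct numbers $z_1,\dots,z_N$, put $Q(z)=\prod_j(1-z/z_j)$ and consider
\begin{equation}\label{TQ}
 (z/r)^N\Lambda(z)Q(z)=e^{i\theta}(1-z/r)^{2N}Q(r^2z)+e^{-i\theta}(1-rz)^{2N}Q(z/r^2).
\end{equation}
The ratio of the two terms on the right is
\begin{equation}\label{A}
 A(z)=e^{2i\theta}\omega z^N\frac{(1-r/z)^{2N}}{(1-rz)^{2N}}\prod_j\frac{1-r^2z/z_j}{1-r^2z_j/z},\qquad\omega=\prod_j(-z_j).
\end{equation}
We use the algebraic Bethe ansatz and its norm formula~\cite{KBI} in the following form. Suppose that $A(z_j)=-1$ for all $j$, that these equations have nonzero Jacobian, and that no $z_j$ equals $r^{\pm1}$ or $r^2z_l$. Then~\eqref{TQ} defines the eigenvalue of a nonzero common eigenvector of the six-vertex matrices.

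We construct the roots through a nonlinear integral equation of the type introduced in~\cite{KBP,DdV}; see~\cite{Rut} for the massive regime. Define
\[
 \psi(z)=z\exp\sum_{m\ne0}\frac{z^m}{m\cosh(m\lambda)}
 =z\prod_{l\ge0}\Bigl(\frac{1-r^{2l+1}/z}{1-r^{2l+1}z}\Bigr)^{2(-1)^l}.
\]
Then $\psi(1/z)=1/\psi(z)$ and $|\psi|=1$ on the unit circle. Comparing with~\eqref{xi} gives $\psi(-r)=-k$. The product formula for Jacobi's function $\sn$ gives
\begin{equation}\label{sn}
 \psi(re^{iy})=-k\,\sn^2(\mathsf Ky/\pi),
\end{equation}
where the nome is $r^2$, the modulus is $k$, and $\mathsf K$ is the quarter period. By the three-circles theorem, $|\psi|\le k^{3/4}$ on $|z|=r^{3/4}$.

Let $u$ be bounded and holomorphic on $\mathcal A=\{r^{3/4}\le|z|\le r^{-3/4}\}$, and put $\mathfrak a=e^{i\theta+u}\psi^N$. Write $f_m$ for the Laurent coefficients of $f=\log(1+\mathfrak a)$ on the inner circle. Write $\bar f_m$ for those of $\bar f=\log(1+1/\mathfrak a)$ on the outer circle. The equation is
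\begin{equation}\label{nlie}
 u(z)=\sum_{m\in\Z}\frac{d_mz^m}{1+r^{-2|m|}},\qquad d_m=f_m-\bar f_m.
\end{equation}

\begin{lemma}\label{roots}
For $|\operatorname{Im}\theta|\le\lambda+1$, equation~\eqref{nlie} has a solution with $\|u\|_\infty\le N^Ck^{3N/4}$, holomorphic in $\theta$. For $\theta$ imaginary in this range, it gives the Perron eigenvalue through~\eqref{TQ}, and
\begin{align}
 \sum_jz_j^{-m}&=\frac{N}{\cosh(m\lambda)}-\frac{m\,d_m}{1+r^{2|m|}}\qquad(m\ne0),\label{power}\\
 \log\Lambda(1)&=\sum_{m\in\Z}\frac{r^mf_m+r^{-m}\bar f_m}{2\cosh(m\lambda)}+(\text{a term independent of }\theta).\label{logL}
\end{align}
\end{lemma}

\begin{proof}
On the unit ball of the supremum norm, the right side of~\eqref{nlie} has norm and Lipschitz constant at most $Ck^{3N/4}\sum_mr^{|m|/2}=o(1)$. So it has a unique fixed point there. The same bound holds when $\lambda$ is increased with $N$ and the range of $\theta$ fixed. The implicit function theorem gives analytic dependence on $(\lambda,\theta)$.

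By the argument principle, $1+\mathfrak a$ has $N$ zeros $z_j$ in $\mathcal A$. Write $1+\mathfrak a=e^{h}\prod_j(z-z_j)$ with $h$ holomorphic. On the inner and outer circles, respectively,
\begin{equation}\label{factor}
 f=h+\log\omega+\sum_j\log(1-z/z_j),\qquad
 \bar f+\log(z^{-N}\mathfrak a)=h+\sum_j\log(1-z_j/z).
\end{equation}
Subtracting Laurent coefficients and using~\eqref{nlie} gives~\eqref{power} and $\omega=e^{-i\theta+d_0/2}$. These identities say that $\log(z^{-N}\mathfrak a)$ and $\log(z^{-N}A)$ have the same coefficients. Hence $\mathfrak a=A$, and the $z_j$ solve the Bethe equations. Formula~\eqref{TQ} becomes
\begin{equation}\label{prod}
 r^N\Lambda(z)=e^{h(z)-i\theta}(1-rz)^{2N}\prod_j(1-r^2z_j/z).
\end{equation}
By~\eqref{factor}, $h_m=f_m$ for $m<0$, and $h_0=i\theta+(f_0+\bar f_0)/2$. For $m>0$, $h_m$ is $\bar f_m$ plus the $m$th coefficient of $\log(z^{-N}\mathfrak a)$. Substitution in~\eqref{prod} gives~\eqref{logL}.

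It remains to identify this function with the Perron eigenvalue. Take $\theta$ real and near zero, and let $\lambda\to\infty$. The roots converge to those of $1+e^{i\theta}z^N$. The Jacobian in logarithmic variables converges to $N\mathrm I$ plus the all-ones matrix. So the Bethe vector is nonzero, and~\eqref{prod} gives $r^N\Lambda(1)\to1$.

After multiplication by $r^N$, the six-vertex matrix at $z=1$ converges to a matrix that exchanges the two alternating arrow configurations, with reciprocal phases, and annihilates the others. It therefore has exactly one eigenvalue near $1$. Likewise, $r^NV(1)$ converges to the exchange of the two pairings made of small arcs. Its Perron vector converges to their sum, and the leading term of its image is a nonzero combination of the two alternating configurations. This image is thus proportional to the Bethe vector for large $\lambda$. Both eigenvalues are analytic in the parameters. The identification extends to imaginary $\theta$ and to the original $\lambda$.
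\end{proof}

\subsection{Evaluation of the rates}

\begin{proof}[Proof of Proposition~\ref{rates}]
By~\eqref{TQ} and~\eqref{power}, the coefficient of $z$ in $(z/r)^N\Lambda(z)$ is
\[
 -2N\tilde n\,\frac{n^2-2}{n}-\frac{1-r^2}{1+r^2}\,(e^{i\theta}-r^{-2}e^{-i\theta})\,d_1.
\]
Compare with Lemma~\ref{expand}, using $\tilde n^2-n^2=r(e^{i\theta}-r^{-2}e^{-i\theta})(r^{-1}e^{i\theta}-re^{-i\theta})$. Cancel the common factor and let $e^{i\theta}\to1/r$. This gives
\begin{equation}\label{s}
 s=-\frac{2n}{1-r^2}\,\frac{d_1}{r^{-2}-r^2}.
\end{equation}

On their circles, $f=e^{i\theta}\psi^N$ and $\bar f=e^{-i\theta}\psi^{-N}$ up to errors $O(N^Ck^{3N/2})$. Cauchy's estimate gives the same bound for the $\theta$-derivatives at $e^{i\theta}=1/r$. In the main terms, move the contours to $|z|=r^{\pm1}$ and apply~\eqref{sn}. Equations~\eqref{rho}, \eqref{logL} and~\eqref{s} give, with errors of the same form,
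\begin{equation}\label{integrals}
 \varrho\simeq\frac n2\int_0^{2\pi}D(y)\,M(dy),\qquad
 s\simeq\frac{2n}{1-r^2}\int_0^{2\pi}(-\cos y)\,M(dy).
\end{equation}
Here $M(dy)=k^N\sn^{2N}(\mathsf Ky/\pi)\,dy/2\pi$ and, by Poisson summation,
\begin{equation}\label{D}
 D(y)=\sum_{m\in\Z}\frac{e^{imy}}{\cosh(m\lambda)}=\frac\pi\lambda\sum_{l\in\Z}\frac1{\cosh(\pi(y+2\pi l)/2\lambda)}.
\end{equation}

The mass of $M$ is at least $N^{-C}k^N$, since $\sn$ is $1$-Lipschitz and $\sn\mathsf K=1$. Also
\[
 1-\sn^2(\mathsf K+v)\ge(1-k^2)\sn^2v\ge cv^2/(\xi\mathsf K^2)\qquad(|v|\le\mathsf K).
\]
As $N\ge\xi^4$, the part of $M$ outside $|y-\pi|\le N^{-1/4}$ has relative mass at most $e^{-cN^{1/4}}$. By~\eqref{D}, $|D'/D|\le\pi/(2\lambda)$ and $N^{-C}\le D\le N^C$. We may therefore replace $y$ by $\pi$ in the integrands of~\eqref{integrals}. Thus $2\varrho/s=(1+o(1))(1-r^2)D(\pi)/2$, and the two-sided bounds follow as well.
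\end{proof}

\begin{remark}
There is an elementary check as $q\to\infty$ with $N$ fixed. Walls become uniform zigzag paths, and selecting an edge fills the slope below it down to the next valley. The mean number of absorbed vertices is $2N/(N+1)$, so the wall moves at speed $4N/(N+1)$. In this limit $\sn=\sin$ and $D=1$, and~\eqref{integrals} gives the same value for $s/\varrho$.
\end{remark}

\section{Estimates for long loops}\label{s:long}

A \emph{dyadic slab} of width $b$ is a set $\{lb\le i\le(l+1)b\}$, where $l\in\Z$ and $b\le N$ is a power of two. A strand \emph{crosses} it if the strand stays in it and joins its two sides.

\begin{proposition}\label{long}
The following estimates hold under $\phi_N$.
\begin{enumerate}
\item[(i)] Partition the cylinder into dyadic slabs of widths $b_l$. The probability that, for each $l$, the $l$th slab is crossed by $m_l$ disjoint strands within $\{|j|\le N^3\}$ is at most
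$\prod_lN^{Cm_l}k^{m_lb_l/2}$.
\item[(ii)] For $d\ge N/10$, the probability that a loop through a given tile has diameter at least $d$ is at most $e^{-cd/\xi}$.
\end{enumerate}
\end{proposition}

We need two preliminary facts.

\begin{lemma}\label{RP}
The measure $\phi_N$ is reflection positive in the circles $\{j=j_0\}$ and in the pairs of lines $\{i=i_0\}\cup\{i=i_0+N\}$, for integers $i_0,j_0$.
\end{lemma}

\begin{proof}
Approximate by symmetric finite cylinders with free ends. In each case the two halves are planar graphs that share only vertices on one face. They interact through the matrix $q^{|\sigma\vee\sigma'|}$, indexed by noncrossing partitions of these vertices. This matrix is diagonally congruent to the meander matrix with loop weight $n$. The latter is positive definite for large $n$, and its determinant has no zero for $n\ge2$~\cite{DGG}. It is therefore positive definite.
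\end{proof}

\begin{lemma}\label{stack}
Consider the event that there are $m$ consecutive essential loops, the first in $\{|j|\le N^3\}$, such that any two successive ones lie in a common band of height $2N^3$. Its probability is at most $(N^Ck^N)^m$.
\end{lemma}

\begin{proof}
The expected number of choices for the first loop is at most $CN^3\varrho$. Condition on one loop and everything below it. By duality, assume that it bounds an essential primal cluster from above. The law above the upper wall $\Gamma$ is then $\phi_\Gamma$. Repeatedly reveal and remove the cluster of a lowest remaining vertex. After $CN^4$ steps, every vertex at an admissible height has been removed. By Lemma~\ref{constant}, each step finds an essential cluster with conditional probability at most $s$. Apply Proposition~\ref{rates} and iterate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{long}]
For (i), first fix the endpoints of the strands, with at most $N^{Cm_l}$ choices in the $l$th slab. Call the resulting event $E_l$. Let $\mathfrak z(E_l)$ be the probability that all its reflected copies around the cylinder occur. Since endpoints match under reflection, these copies form $m_l$ essential loops. Lemma~\ref{stack} gives $\mathfrak z(E_l)\le(N^Ck^N)^{m_l}$.

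The chessboard estimate~\cite{FILS} gives $\mathfrak z(E\cap E')\le\mathfrak z(E)^{1/2}\mathfrak z(E')^{1/2}$ for events in the two halves of a dyadic slab. Iterating, we obtain
\[
 \phi_N\Bigl(\bigcap_lE_l\Bigr)\le\prod_l\mathfrak z(E_l)^{b_l/2N},
\]
which proves (i).

For (ii), put $b=2^{-10}N$. Call a $b\times4b$ or $4b\times b$ rectangle with corners in $b\Z^2$ \emph{bad} if a strand crosses it in the short direction. Fix the endpoints of this strand and repeat the event by reflections around the cylinder and up to height $h$.

If the crossing is horizontal, we get an essential loop in each band of height $4b$. By Lemma~\ref{stack} this has probability at most $(N^Ck^N)^{h/4b}$.

If it is vertical, each slab of width $4b$ contains both a primal and a dual vertical crossing. Take three adjacent slabs, and condition on the outermost dual crossings in the first and third. The region between them is planar and has free sides. Changing the conditions on its top and bottom to free costs at most $q^{CN}$. Since $\phi^0(x\leftrightarrow y)\le e^{-\|x-y\|_\infty/\xi}$ by supermultiplicativity, the primal crossing in the middle slab has probability at most $q^{CN}N^2e^{-h/\xi}$.

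In both cases, as $h\to\infty$, the cost per rectangle is at most $e^{-cN/\xi}$. Use the chessboard estimate around the cylinder and the multiple reflection bound along it~\cite[Section~10.5]{GJ}. Any $m$ specified rectangles from one tiling are then all bad with probability at most $(CN^2e^{-cN/\xi})^m$. There are only eight tilings. A loop of diameter $d$ yields at least $cd/b$ bad rectangles from one of them, with at most $C^{d/b}$ choices. This proves (ii).
\end{proof}

\section{The winding at a contact}\label{s:winding}

In this section $q_0=5$ and $\xi^4\le N<2\xi^4$. Thus $\log N\asymp\log\xi\asymp1/\lambda$.

\begin{proposition}\label{delta}
The quantity $\delta$ in Proposition~\ref{compare} tends to zero as $q\downarrow4$.
\end{proposition}

Let $B_\ell$ be the union of the tiles within supremum distance $\ell$ of $e_0$, and put $K_\ell=1+\ell/\xi$. Let $Y_\ell$ be the maximal number of disjoint strands of diameter at least $\ell$ in $B_{4\ell}\setminus B_\ell$. Scales $\ell$ are powers of two. Bounded scales are absorbed in the constants.

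\subsection{Crossing estimates}

We use the renormalization inequality of~\cite[Section~5]{DT}. In the original coordinates, define
\[
 p_m=\limsup_{\alpha\to\infty}\phi^0_{[0,\alpha m]\times[-m,2m]}\bigl([0,\alpha m]\times[0,m]\text{ is crossed horizontally}\bigr)^{1/\alpha}.
\]
The inequality states that
\begin{equation}\label{renorm}
 p_{3m}\le t^Cp_m^{\,3-9/t}\qquad\text{for all }m\in9\mathbb N\text{ and integers }t\ge2.
\end{equation}
The constant in its proof depends only on an upper bound for $q$ and on lower bounds for crossings with favorable boundary conditions. At the self-dual point these are uniform for $q\in(4,5]$.

\begin{lemma}\label{rsw}
The following bounds hold uniformly for $q\in(4,5]$.
\begin{enumerate}
\item[(i)] A tube of length $O(\ell)$ and width at least $c\min(\ell,\xi)$ is crossed lengthwise by an open path with probability at least $e^{-CK_\ell}$, whatever the configuration outside it. The same holds for dual paths.
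\item[(ii)] For a rectangle or annulus of size $O(\ell)$, changing boundary conditions at distance at least $c\min(\ell,\xi)$ changes the probability of any event inside by a factor at most $e^{CK_\ell}$.
\item[(iii)] Whatever the configuration outside $B_{8\ell}\setminus B_{\ell/2}$, the probability that $Y_\ell\ge m$ is at most $e^{(C-cm)K_\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Iterate~\eqref{renorm}, taking $t=(l+3)^2$ at step $l$. If $p_m$ is below a small constant, this gives $p_{3^lm}\le e^{-3^l}$ for all $l$. On the other hand, concatenating connections by FKG gives $\limsup_m(-m^{-1}\log p_m)\le C/\xi$. Hence $p_m\ge c$ for all $m\in9\mathbb N$ with $m\le c\xi$.

Cut a long rectangle into pieces of length $12m$. It follows that, in $[0,12m]\times[-m,2m]$ with wired short sides and free long sides, the rectangle $[3m,9m]\times[0,m]$ is crossed with probability at least $p_m^{12}$. By self-duality, whatever happens elsewhere, each of the two end squares has a dual vertical crossing with probability at least $c$. Conditioning on the outermost such crossings shows that the middle rectangle is crossed with probability at least $c$ under free boundary conditions. Now FKG gives (i), and duality gives its dual version.

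For (ii), the ratio of the probabilities of a configuration under a given boundary condition and under the free one is increasing in that configuration. It suffices to treat the fully open and fully closed configurations. For these, the ratio is controlled by the probability of dual circuits in the surrounding collars, which is at least $e^{-CK_\ell}$ by (i).

For (iii), each counted strand crosses one of boundedly many rectangles of size comparable to $\ell$. Consider $m$ horizontal strands crossing one rectangle. By (ii), we may use the free measure on its enlargement by $\min(\xi,\ell/100)$. Reveal the lowest dual crossing, then the lowest primal crossing above it, and continue alternately. It suffices to show that, given a dual crossing so revealed, another primal crossing has probability at most $e^{-cK_\ell}$.

For bounded $K_\ell$, a blocking dual path occurs with probability at least $c$ by (i). For large $K_\ell$, the region above the dual crossing has free boundary except on two segments of length $\xi$ at its ends. By (i), dual paths within distance $4\xi$ cut off both segments with probability at least $c$, even after conditioning on the middle third of the rectangle. Hence the middle third is crossed with probability at most $C$ times its $\phi^0$-probability. Gluing connections by circuits at scale $\xi$ and using the definition of $\xi$ gives
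\[
 \phi^0(B_\xi\leftrightarrow x+B_\xi)\le Ce^{-\|x\|_\infty/\xi}.
\]
The required probability is therefore at most $CK_\ell^2e^{-cK_\ell}\le e^{-c'K_\ell}$.
\end{proof}

We will also use a deterministic bound. Follow a strand in the plane from infinity towards $e_0$. Let $X$ be the change of its argument about the center of $e_0$ between its first visits to $B_{2\ell}$ and $B_\ell$. Then
\begin{equation}\label{XY}
 |X|\le C(1+Y_\ell).
\end{equation}
Indeed, an excursion outside $B_{2\ell}$ avoids the earlier part of the strand, so it changes the argument by at most $2\pi$. At most $Y_\ell$ such excursions leave $B_{4\ell}$. The remaining pieces lie in $B_{4\ell}\setminus B_\ell$, where every half-turn has diameter at least $\ell$.

\subsection{A law of large numbers for four arms}

An \emph{exterior condition} $\eta$ for a box is a planar configuration outside it in which exactly four strands join the box to infinity. Let $\phi^\eta$ be the induced measure in the box. Let $\mathsf A$ be the event that $e_0$ is closed and its four outgoing strands go to infinity, and put $\PP_\eta=\phi^\eta(\cdot\mid\mathsf A)$. We assume that $\mathsf A$ is possible. Conditioning $\PP_\eta$ on the $\sigma$-field $\mathcal F_\ell$ generated by the exterior of a smaller box $B_\ell$ gives a measure of the same form.

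\begin{lemma}\label{lln}
Let $R\le\xi\log^4\xi$, and let $\eta$ be an exterior condition for $B_{32R}$. Let $W$ be the change of argument of one of the four strands between its first visit to $B_R$ and its arrival at $e_0$. For every fixed $\beta>0$,
\[
 \PP_\eta\bigl[e^{\beta\lambda|W|}\bigr]\longrightarrow1\qquad(q\downarrow4),
\]
uniformly in $R$ and $\eta$.
\end{lemma}

The proof follows the coupling scheme of~\cite{GPS}, which was applied to windings in critical percolation in~\cite{Yao13}. We use~\cite[Theorem~1]{GMM} in the following form. For \emph{any} law on configurations, there is an exploration of an annulus with this property. Given four alternating arms, with probability at least $c$ it reveals four alternating paths that start on one prescribed boundary and are exposed towards the other. Here \emph{exposed} means that there is a tube of boundedly many boxes, at the scale of the second boundary and starting beyond it, every crossing of which meets the path. The parts of the four tubes before the paths are unexplored and disjoint.

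\begin{proof}
\emph{Comparison of exterior conditions.} Let $\eta$ be an exterior condition for $B_{32\ell}$. Let $\mathsf A^{\rm out}$ be the event of four alternating arms from $B_{8\ell}$ to infinity. Let $\mathsf A^{\rm in}$ be the event that $e_0$ is closed and has four alternating arms to $\partial B_{\ell/2}$. For every configuration $\iota$ in $B_{\ell/8}$, we claim that, up to a factor $e^{\pm CK_\ell}$,
\begin{equation}\label{glue}
 \phi^\eta(\mathsf A\mid\iota)\asymp\phi^\eta(\mathsf A^{\rm out})\,\phi^0(\mathsf A^{\rm in}\mid\iota).
\end{equation}
The upper bound follows from Lemma~\ref{rsw}(ii). For the lower bound, replace infinity by the boundary of a box reached by no exterior strand attached to $B_{32\ell}$ except the four infinite ones. Apply the exposition theorem, under the conditioned measures, to the outer arms and then to the inner arms. Join the exposed paths through four disjoint tubes. Each exposed path has the favorable color for its tube. By Lemma~\ref{rsw}(i), the four connections thus cost at most $e^{-CK_\ell}$. This proves~\eqref{glue}.

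Consequently, the law of $\iota$ under $\PP_\eta$ is within a factor $e^{CK_\ell}$ of $\phi^0(\cdot\mid\mathsf A^{\rm in})$. Inserting $\{Y_\ell\ge m\}$ in the upper bound and using Lemma~\ref{rsw}(iii) also gives
\begin{equation}\label{tail}
 \PP_\eta(Y_\ell\ge m)\le\min\{1,e^{(C-cm)K_\ell}\}\le Ce^{-cm}.
\end{equation}

\emph{Coupling.} Suppose $\ell\le\xi$, and consider the annulus $B_{\ell/8}\setminus B_{2^{-l}\ell}$. After four consecutive crossing strands have been revealed, the remaining sector has the same color on both sides. At every scale, a path of this color joins its sides with probability at least $c$. So six crossing strands are at most $C(1-c)^l$ times as likely as four. The gluing above also gives quasi-multiplicativity of four-arm probabilities below $\xi$. For a fixed large $l$, exactly four strands therefore cross this annulus with probability at least $1/2$ under $\phi^0(\cdot\mid\mathsf A^{\rm in})$.

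It follows that any two exterior conditions can be coupled so that, with probability at least $c$, the configurations in this annulus agree and have exactly four crossing strands. On this event the conditional laws further inside coincide. Indeed, the four arms must use those strands, and no other loop meeting the inner box crosses the annulus. After a failure, repeat at the next available scale.

\emph{Moments.} Let $X_\ell$ be the average of the increment in~\eqref{XY} over the four strands. It is $\mathcal F_\ell$-measurable. As the strands are disjoint, $W=\sum_{\ell<R}X_\ell+O(1)$. Reflection in the line containing $e_0$ changes the sign of $X_\ell$. Couple an exterior condition with its reflection, and use~\eqref{XY} and~\eqref{tail} on the failure event. This gives
\[
 \bigl|\PP_\eta[X_\ell\mid\mathcal F_{\ell'}]\bigr|\le C\bigl(\ell/\min(\ell',\xi)\bigr)^c\qquad(\ell'\ge32\ell).
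\]
There are $O(\log\xi)$ scales, of which only $O(\log\log\xi)$ exceed $\xi$. Hence $\PP_\eta[W^2]\le C\log\xi$, and $\lambda W\to0$ in probability.

Finally, split the scales into five residue classes. Successive conditioning with~\eqref{tail}, followed by H\"older's inequality, gives $\PP_\eta[\exp(c\sum_\ell Y_\ell)]\le\xi^C$. By Jensen's inequality, $\PP_\eta[e^{2\beta\lambda|W|}]\le C_\beta\xi^{C\beta\lambda}$, which is bounded. This gives uniform integrability and completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{delta}}

Choose a power of two $R\asymp\xi\log^3N$. By Propositions~\ref{compare} and~\ref{rates},
\begin{equation}\label{denom}
 \phi_N[\nu;\cT]\ge\max\{\phi_N(\cT),\,N^{-C}k^{2N}\}.
\end{equation}
Since $\nu\le e^{CN}$, Proposition~\ref{long}(ii) allows us to discard the event that some loop meeting $B_{32R}$ leaves $\{|j|\le N^3\}$. We work on its complement.

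Let $J$ be the larger of the numbers of strands crossing the slabs $\{0\le i\le R/2\}$ and $\{N\le i\le N+R/2\}$ within $\{|j|\le N^3\}$. On $\cT$, every slab is crossed by the two essential loops through $e_0$, so $J\ge2$. Put $Y=\sum_{\ell<R}Y_\ell$.

Up to a bounded error, $\pi w/2$ is the change of argument along a lifted loop followed from infinity to $e_0$. Before the loop first visits $B_R$, each half-turn crosses a fixed lift of the first slab. Together with~\eqref{XY}, this gives
\begin{equation}\label{wbound}
 |w|\le C(J+Y+\log N).
\end{equation}

\emph{The case $J\ge3$.} Complete either slab to a partition into $O(\log N)$ dyadic slabs. Proposition~\ref{long}(i) gives, for $m\ge3$,
\[
 \phi_N(\cT,\,J\ge m)\le N^{C(\log N+m)}k^{2N+(m-2)R/4}\le k^{2N}e^{-cm\log^3N}.
\]
Next keep only the crossing requirements on the slabs that avoid $B_{32R}$. Their probability is at most $k^{2N}e^{C\log^3N}$. Given the exterior of this box, Lemma~\ref{rsw}(iii) bounds the mean of $e^{cY}$ by $\xi^C$, as at the end of the preceding proof. Thus
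\[
 \phi_N(\cT,\,Y\ge y)\le k^{2N}e^{C\log^3N-cy}.
\]
A weighted geometric mean of these two estimates gives
\[
 \phi_N(\cT,\,J=m,\,Y=y)\le k^{2N}e^{-c(m\log^3N+y)}\qquad(m\ge3).
\]
By~\eqref{wbound}, for small $\lambda$ we get $\phi_N[\nu^3;\cT,\,J\ge3]\le k^{2N}e^{-c\log^3N}$. This is negligible by~\eqref{denom}.

\emph{The case $J=2$.} A strand that leaves $B_{32R}$ and returns to it after going around the cylinder must cross the second slab. Hence there are exactly two such strands, a property of the exterior of $B_{32R}$ alone. Condition on an exterior with this property that is compatible with $\cT$. Cut the two strands, send their four ends to infinity, and redraw the exterior in the plane. This gives an exterior condition $\eta$.

A loop meeting the box is essential exactly when it uses one of the two strands. Therefore $\cT$ becomes $\mathsf A$, and the conditional law in the box given $\cT$ is $\PP_\eta$. The other exterior strands keep their changes of argument. On $\{J=2\}$ we thus have $|w|\le C(1+|W|)$. Lemma~\ref{lln} now gives
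\[
 \phi_N[\nu(\nu-1)^2;\cT,\,J=2]=o(1)\,\phi_N(\cT).
\]
Together with~\eqref{denom}, this proves $\delta\to0$.\qed

\section{From the cylinder to the plane and the main theorem}\label{s:proof}

The planar time constant per unit height is $\mu_q/2$. On the cylinder, half of the height is occupied by the wired phase, where travel is free. This explains the factor four below.

\begin{proposition}\label{plane}
For fixed $q>4$, $\limsup_{N\to\infty}4\mu^{(N)}\le\mu_q$. Moreover,
\[
 \mu_q\le(4+o(1))\,\mu^{(N)}+C/N .
\]
\end{proposition}

Put $H=N^2$ and $\mathcal B=\{0\le j\le H\}$. Let $G$ be the event that all primal clusters meeting $\mathcal B$ have diameter at most $N/10$. Define $G^*$ similarly for dual clusters. If both fail, a loop separating a large primal cluster from a large dual cluster meets $\mathcal B$ and has diameter at least $N/10$. Proposition~\ref{long}(ii) and self-duality give
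\begin{equation}\label{half}
 \phi_N(G)=\phi_N(G^*)\ge\tfrac12-o(1).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{plane}]
\emph{The first inequality.} Fix $\varepsilon>0$. For a sufficiently large fixed free box, the mean passage time inside it, from the middle of its bottom to the middle of its top, is at most $\mu_q/2+\varepsilon$ per unit height. Indeed, approximate the mean passage time over a fixed long segment in a finite free box, and concatenate translates of that segment.

Stack these boxes along the axis of the cylinder. The measure $\phi_N$ dominates the product of their free measures. For $T_H=T((0,0),(0,H))$, the law of large numbers therefore gives
\[
 \E\bigl(T_H-(\mu_q/2+2\varepsilon)H\bigr)_+=o(H).
\]
On $G^*$ an open path crosses $\mathcal B$, so $T_H$ is at most the total cost of the bottom and top rows of tiles. This has mean $O(N)$. By subadditivity and~\eqref{half},
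\[
 \mu^{(N)}\le\frac{\E T_H}H\le\Bigl(\frac12+o(1)\Bigr)\Bigl(\frac{\mu_q}2+2\varepsilon\Bigr)+o(1).
\]

\emph{The second inequality.} Let $T_{\mathcal B}$ be the least cost of a crossing of $\mathcal B$ from bottom to top. Superadditivity gives $\E T_{\mathcal B}\le H\mu^{(N)}$, so
\begin{equation}\label{block}
 \E[T_{\mathcal B}\mid G]\le(2+o(1))H\mu^{(N)}.
\end{equation}
We lift a crossing to the plane by an exploration, as in the covering argument of~\cite{BS}.

Under $\phi_N(\cdot\mid G)$, run Dijkstra's algorithm from row $0$, one cluster at a time. Whenever a new vertex $y\in\mathcal B$ is reached, query one by one all unrevealed edges incident to its cluster. Stop on reaching row $H$. Lift row $0$ to a horizontal segment of the plane, and lift each further vertex along the edge by which it is first reached. Each time an edge is queried, query also its lift from the current cluster, in a plane configuration with law $\phi^0$. Give the two edges the same variable $t_e$.

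We claim that the lifted edge is always conditionally at least as likely to be open. Let $U$ consist of the edges within distance $N/2$ of $y$ that are not incident to completed clusters. Let $p_U$ be the probability that the queried edge is open under the free measure on $U$, given the partial exploration of the current cluster.

On the cylinder, $G$ prevents the cluster of $y$ from reaching distance $N/2$. Condition further on all clusters that do reach that distance or lie beyond it. What remains is a free measure on a subgraph of $U$, conditioned on the partial exploration and on the decreasing event $G$. The conditional probability on the cylinder is thus at most $p_U$. In the plane, the only revealed edges in the lift of $U$ are those of the partial exploration. By induction they are at least as open as on the cylinder. The conditional probability in the plane is thus at least $p_U$. A common uniform variable at each query preserves the order and proves the claim.

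We obtain a planar path from the initial segment to height $H$ whose cost is at most $T_{\mathcal B}$. Repeat the construction from a segment at height $H+2N$ directly above its endpoint. Edges revealed earlier lie outside all the new sets $U$, so the comparison remains valid. The endpoint can be joined to every vertex of the new segment using $O(N)$ edges. Given the previous segment, it has only polynomially many possible positions. The expected joining cost is therefore $O(N)$, by a union bound for sums of exponential variables.

After $m$ repetitions we have reached height at least $mH$. By~\eqref{block}, the expected cost is at most $m\bigl((2+o(1))H\mu^{(N)}+CN\bigr)$. The shape theorem for ergodic passage times~\cite{Boi}, with convexity and reflection symmetry, shows that the passage time from the origin to height $h$ is asymptotic to $\mu_qh/2$. Let $m\to\infty$ and apply Fatou's lemma.
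\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $q>4$ and let $N\to\infty$. Propositions~\ref{compare}, \ref{rates} and~\ref{plane} give
\[
 \mu_q\ge\limsup_{N\to\infty}4\mu^{(N)}\ge\lim_{N\to\infty}\frac{2\varrho}s=\mu_q^*.
\]
Now let $q\downarrow4$ with $\xi^4\le N<2\xi^4$. The same propositions and Proposition~\ref{delta} give
\[
 \mu_q\le(1+o(1))(1+C\sqrt\delta)\,\frac{2\varrho}s+\frac CN=(1+o(1))\mu_q^*+O(\xi^{-4}).
\]
Finally,~\eqref{D} gives $D(\pi)\sim(4\pi/\lambda)e^{-\pi^2/2\lambda}$. Since $\sqrt{q-4}=2\sinh\lambda$, we obtain
\[
 \mu_q^*=\frac{1-e^{-2\lambda}}2D(\pi)\sim4\pi e^{-\pi^2/\sqrt{q-4}}\sim\frac{\pi}{2\xi},
\]
where the last step is~\eqref{xi}. The error $O(\xi^{-4})$ is negligible, and the theorem follows.
\end{proof}

\end{document}
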